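\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\RM}{RM}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[A VOA of central charge $64$]{A rational vertex operator algebra of central charge $64$ with no primary vectors below weight eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

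\begin{abstract}
In this article, we construct a unitary, strongly rational vertex operator algebra (VOA) of central charge $64$ that agrees with its Virasoro subVOA in all weights up to $7$. An orbifold of the VOA of a rootless lattice always contains a primary vector of weight $4$. We remove this vector by an extra automorphism of an extraspecial orbifold of the Barnes--Wall lattice VOA of rank $64$. The same orbifold gives a rational conformal field theory of central charge $64$ with spectral gap $4$.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{minimal weight} of a unitary vertex operator algebra (VOA) is the smallest positive weight of a Virasoro primary vector. The \emph{gap} of a full conformal field theory is the smallest positive value of $h+\bar h$ on its primary vectors. The study of extremal VOAs \cite{Ho95} and of three-dimensional gravity \cite{Wi07} raised the problem of making these numbers large when the central charge is large.

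The usual source of examples is the orbifold construction for lattice VOAs \cite{GK19,GK21}. Keller, Roberts and Roberts \cite{KRR} divided Barnes--Wall lattice VOAs by extraspecial $2$-groups. Assuming that an anomaly vanishes, they obtained a holomorphic VOA of central charge $128$ and minimal weight $4$. Recently, Ji and Tian \cite{JT26} constructed full theories of gap $4$ from $E_8^{\otimes3}$ and from unimodular Barnes--Wall lattices. To our knowledge, all the theories of gap $4$ in the literature have central charge at least $128$.

There is a well-known reason why these constructions stop at $4$. If a lattice $L$ has no roots, then $\Aut V_L$ fixes the orthogonal invariants of the Heisenberg VOA, and these contain a primary vector of weight $4$. Hence the following problem comes before any larger gap: \emph{can a unitary rational VOA of large central charge have minimal weight greater than $4$?} Such VOAs arise as fixed points in the VOAs of class $\mathcal S^4$ in the sense of \cite{Ma01}. The examples include the Moonshine VOA and the $\Z_2$-orbifolds attached to the Barnes--Wall lattices of rank $16$ and $32$ \cite{Ho08,Sh04,Sh14,HS16}. We know of no example in the literature with central charge greater than $32$.

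In this article, we construct a unitary, strongly rational VOA $W$ of central charge $64$ and prove the following two theorems.

\begin{thm}\label{Thm:1}
The group $\Aut W$ is finite, and $U=W^{\Aut W}$ is a unitary, strongly rational VOA of central charge $64$. For $n\le 7$, the space $U_n$ lies in the Virasoro subVOA. Thus $U$ has minimal weight at least $8$.
\end{thm}

\begin{thm}\label{Thm:2}
The VOA $W$ has minimal weight $4$, and every irreducible $W$-module other than $W$ has lowest weight at least $2$. Thus the diagonal theory of $W$ is a modular invariant rational theory with $c=\bar c=64$ and gap $4$.
\end{thm}

Theorem \ref{Thm:1} says that $W$ is of class $\mathcal S^7$, so its homogeneous subspaces are conformal $7$-designs \cite{Ho08}. We do not obtain a full theory of gap greater than $4$, or a family of unbounded central charge. Those problems remain open.

The proof runs as follows.

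First, we take the Barnes--Wall lattice $L$ of rank $64$ and the extraspecial subgroup $E\cong2^{1+12}_+$ of $O(L)$. The lattice $L$ is not unimodular, and $E$ acts trivially on $L/2L^*$. This gives a lift of $E$ and a twisted module $V_L^T$ that are compatible with all of $O(L)$. We set $W=V_L^E\oplus(V_L^T)^E$.

Next, we realize a subVOA $W^0$ of $W$ inside a second lattice VOA, on which $SL_2(\C)^{64}$ acts. An element of that group preserves $W^0$, and we show that it lifts to the $\Z_2^2$-graded simple current extension $W$. This is a non-abelian version of the triality of \cite{FLM,DGM90,Sh04}.

Finally, a criterion of Tits \cite{Ti84}, in the form given in \cite{CLS18}, shows that $\Aut W$ is finite. Up to weight $7$, the lifts of $O(L)$ fix only the orthogonal invariants of the Heisenberg VOA. Among these, the extra automorphism fixes only the Virasoro descendants of the vacuum.

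\begin{center}
{\bf Notations}

\begin{small}
\begin{tabular}{ll}
$\Vir$& the subVOA generated by the conformal vector.\\
$V^G$& the fixed points of a group $G$ in $V$.\\
$M\circ g$& the module $M$ with vertex operators $Y_M(gv,z)$.\\
$\boxtimes$& the fusion product.\\
$L^*$, $O(L)$& the dual and the isometry group of a lattice $L$.\\
$M(1)$& the Heisenberg VOA of $\h=\C\otimes_\Z L$.\\
$S$& the Fock space of the $(-1)$-twisted Heisenberg algebra of $\h$.\\
$I$& the affine space $\F_2^6$. A $d$-flat is an affine subspace of dimension $d$.\\
$\RM(r)$& the Reed--Muller code of degree $r$ on $I$.
\end{tabular}
\end{small}
\end{center}

\section{Preliminary}
This section collects the known results that the proofs use.

\subsection{Orbifolds and simple current extensions}
All VOAs are defined over $\C$. A VOA is \emph{strongly rational} if it is simple, rational, $C_2$-cofinite, self-dual and of CFT-type. Such a VOA has finitely many irreducible modules, and its automorphisms preserve its invariant bilinear form.

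\begin{thm}\label{Thm:orb}
Let $V$ be strongly rational and let $G$ be a finite subgroup of $\Aut V$.
\begin{enumerate}[{\rm (1)}]
\item $V^G$ is strongly rational {\rm(\cite{CM16} for solvable $G$; \cite{Mc21} and \cite[Theorem 1.4]{Ri26} in general)}.
\item If $G$ is abelian, then its eigenspaces in $V$ are inequivalent simple current $V^G$-modules, and they fuse as the characters of $G$ multiply {\rm(\cite{Mc20})}.
\item Suppose that, for all $g\in G$, the irreducible $g$-twisted $V$-modules other than $V$ have positive lowest weight. Then every irreducible $V^G$-module occurs in an irreducible $g$-twisted $V$-module for some $g\in G$ {\rm(\cite{DRX17})}.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Sh04}]\label{Thm:lift}
In the situation of Theorem \ref{Thm:orb} (2), let $f\in\Aut V^G$. If $M\mapsto M\circ f$ permutes the isomorphism classes of the eigenspaces of $G$, then $f$ extends to an automorphism of $V$ normalizing $G$. The extension is unique up to multiplication by $G$.
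\end{thm}

The next criterion goes back to \cite{Ti84}; see also \cite{Sh14}.

\begin{prop}[{\cite[Section 3.6]{CLS18}}]\label{Prop:Tits}
Let $V$ be a $C_2$-cofinite VOA. If $\Aut V$ has a subgroup $D\cong\Z_2^2$ whose three involutions have finite centralizers, then $\Aut V$ is finite.
\end{prop}

\begin{prop}\label{Prop:uni}
Let $V$ be a unitary, strongly rational VOA.
\begin{enumerate}[{\rm (1)}]
\item If $\Aut V$ is finite, then it preserves the unitary structure, and so $V^G$ is unitary for every subgroup $G$ {\rm(\cite[Theorem 5.21]{CKLW})}.
\item Every irreducible $V$-module is unitary, and every simple conformal extension of $V$ of CFT-type is a unitary VOA {\rm(\cite{OA26} together with \cite{CGGH23})}.
\end{enumerate}
\end{prop}

\subsection{Lattice VOAs}\label{Sec:lat}
Let $L$ be a positive-definite even lattice of rank $n$. Let $\varepsilon:L\times L\to\{\pm1\}$ be bimultiplicative with $\varepsilon(\lambda,\lambda)=(-1)^{\la\lambda|\lambda\ra/2}$. The twisted group algebra $\C\{L\}$ has product $e^\lambda e^\nu=\varepsilon(\lambda,\nu)e^{\lambda+\nu}$. Set $\hat L=\{\pm e^\lambda\mid\lambda\in L\}$ and $V_L=M(1)\otimes\C\{L\}$. Let $\theta$ be the lift of $-1$ with $\theta(e^\lambda)=e^{-\lambda}$, and let $V_L^\pm$ be its eigenspaces. The VOA $V_L^+$ is unitary \cite{DLin14}. If $L$ has no roots, then $\Aut V_L^+$ is finite \cite{Sh04}.

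Let $T$ be a finite-dimensional $\hat L$-module on which $-1$ acts as $-1$ and every $e^{2\lambda}$ acts as $1$. Then $V_L^T=S\otimes T$ is a $\theta$-twisted $V_L$-module with lowest weight space $T$, of weight $n/16$ \cite{FLM}. The element $e^\lambda\in\hat L$ acts on $T$ as $2^{\la\lambda|\lambda\ra}$ times the weight-preserving mode of $e^\lambda\in V_L$. Every ordinary $\theta$-twisted $V_L$-module has this form \cite{Do94}. When $16\mid n$, we write $V_L^{T,+}$ and $V_L^{T,-}$ for the parts with weights in $\Z$ and in $\frac12+\Z$.

\begin{prop}\label{Prop:ext}
Suppose that $16\mid n$, that $\sqrt2L^*$ is even and that $T$ is irreducible. Then $V_L^+\oplus V_L^{T,+}$ is a strongly rational VOA and a $\Z_2$-graded extension of $V_L^+$.
\end{prop}
\begin{proof}
By the fusion rules of \cite{ADL05}, all irreducible $V_L^+$-modules are self-dual simple currents. Those other than $V_L^+$ have positive lowest weight. Since $V_L^{T,+}$ has integral weights, the extension theorem for isotropic subgroups in \cite[Section 4]{EMS20} applies.
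\end{proof}

\section{The Barnes--Wall lattice of rank $64$}
In this section, we fix coordinates for the lattice and compute its tensor invariants of low degree.

\subsection{The lattice and its sublattices}
We identify subsets of $I$ with binary words. The code $\RM(r)$ is spanned by the $(6-r)$-flats, and its dual is $\RM(5-r)$. A quadratic function on an affine space over $\F_2$ of dimension $5$ or $6$ has weight divisible by $4$. Hence
\begin{equation}\label{Eq:div}
|b\cap c|\in4\Z\qquad\text{for } b\in\RM(1),\ c\in\RM(2).
\end{equation}

Let $\{\alpha_i\mid i\in I\}$ be a basis of $\R^{64}$ with $\la\alpha_i|\alpha_j\ra=2\delta_{ij}$, and put $\alpha_c=\sum_{i\in c}\alpha_i$. With $F$ running over the flats, set
\begin{align*}
L&=\Span_\Z\{2^{(2-d)/2}\alpha_F\mid d=\dim F\in\{0,2,4,6\}\},\\
K&=\Span_\Z\{2^{(3-d)/2}\alpha_F\mid d=\dim F\in\{1,3,5\}\}.
\end{align*}
For $b\in\RM(1)$, let $s_b$ negate the $\alpha_i$ with $i\in b$ and fix the others. The maps $s_b$ and the translations of $I$ generate a group $E\cong2^{1+12}_+$, which is irreducible on $\h$. We use the following standard facts about the Barnes--Wall lattice $L$ (see \cite{BE73,NRS01}):
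\begin{enumerate}[(a)]
\item $L$ is even, with minimal norm $8$ and determinant $2^{32}$.
\item $K=2L^*$ and $\sqrt2L^*\cong L$. Thus $L^*$ and $K$ have minimal norms $4$ and $16$.
\item $E$ is normal in $O(L)$, and $O(L)$ induces $\Omega^+_{12}(2)$ on the quadratic space $\bar E=E/\{\pm1\}$.
\end{enumerate}

Let $L_2$ be spanned by the above generators of $L$ with $d\le2$, and $L_1$ by those with $d\le4$. Set
\[
R=\bigoplus_{i\in I}\Z\alpha_i,\qquad L_0=R+L_1,\qquad \gamma=\tfrac14\alpha_I.
\]
Then $L_0$ is the even lattice of all $\frac12\sum x_i\alpha_i$ with $(x_i\bmod2)\in\RM(2)$. Likewise, $L_2$ consists of all $\sum x_i\alpha_i$ with $(x_i\bmod 2)\in\RM(4)$. These lattices are $E$-invariant, and $L$ is the disjoint union of $L_1$ and $L_1+\gamma$.

\begin{lem}\label{Lem:lat}
\begin{enumerate}[{\rm (1)}]
\item $L_1=\{\lambda\in L_0\mid\la\lambda|\alpha_b\ra\in4\Z\text{ for all }b\in\RM(1)\}$, and $L_1\cap R=L_2$.
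\item $E$ acts trivially on $L/K$, and $K=\sum_{g\in E}(1-g)L_1$.
\item The map $q(\lambda)=\la\lambda|\lambda\ra/2\bmod2$ is a non-singular quadratic form on $L/K\cong\F_2^{32}$, and it vanishes on the image of $L_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $L_1'$ be the right-hand side of the first equation. A $d$-flat meets $b\in\RM(1)$ in $0$, $2^{d-1}$ or $2^d$ points, so $L_1\subset L_1'$. Since $\RM(1)^\perp=\RM(4)$, we have $L_1'\cap R=L_2$. Hence $L_1'=L_1+(L_1'\cap R)=L_1$.

(2) Let $v$ be the generator of $L$ attached to a flat $F$. Then $v-s_bv$ is $0$, $2v$, or the generator of $K$ attached to $F\cap b$. For a translation $t$, the vector $v+tv$ is $2v$ or the generator of $K$ attached to $F\cup tF$. As $2L\subset K$, the first claim follows. Every generator of $K$ has the form $v+tv$ with $\dim F\le4$. Since $-t\in E$, the second claim follows.

(3) The radical of the bilinear form modulo $2$ is $2L^*=K$, which has index $2^{32}$ in $L$ by (a). All norms in $K$ and in $L_2$ are divisible by $4$.
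\end{proof}

\subsection{Tensor invariants}
The next lemma is known (cf.\ \cite{NRS01,Ba05}). We include a proof by the orbit count used for Clifford groups in \cite{Zh17}.

\begin{lem}\label{Lem:tensor}
For $r\le7$, the groups $O(L)$ and $O(\h)$ have the same invariants in $\h^{\otimes r}$.
\end{lem}
\begin{proof}
Both groups contain $-1$, so we may assume that $r=2k$ with $k\in\{1,2,3\}$. Choose a representative $g_x\in E$ for each $x\in\bar E$. These elements form a basis of $\End\h\cong\h\otimes\h$. The $E$-invariants in $(\End\h)^{\otimes k}$ are spanned by the tensors $g_{x_1}\otimes\dots\otimes g_{x_k}$ with $\sum x_j=0$, and $O(L)$ permutes these up to sign. Hence the dimension of the $O(L)$-invariants is at most the number of orbits of $\Omega^+_{12}(2)$ on $\bar E^{k-1}$.

Any two vectors are fixed by a common orthogonal transvection, so these are also the orbits of the full orthogonal group. By Witt's theorem, there are $1$, $3$ and $1+6+8=15$ orbits for $k=1,2,3$. The $O(\h)$-invariants have these same dimensions.
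\end{proof}

\section{The VOA $W$ and its automorphism group}
In this section, we define $W$, construct an extra automorphism and prove that $\Aut W$ is finite.

\subsection{The VOA $W$}\label{Sec:W}
Choose an ordered basis of $L/K$ that ends with a basis of the image of $L_2$. Let $\beta$ be the upper triangular bilinear form with $\beta(x,x)=q(x)$, and let $\varepsilon$ be the pull-back of $(-1)^\beta$ to $L$. By Lemma \ref{Lem:lat} (3),
\begin{equation}\label{Eq:eps}
\varepsilon(\lambda,\nu)=1\qquad\text{for }\lambda\in L_2+K,\ \nu\in L.
\end{equation}
We define $V_L$ with this $\varepsilon$. By Lemma \ref{Lem:lat} (2), $\varepsilon$ is $E$-invariant. Hence $E$ acts on $V_L$ with $g(e^\lambda)=e^{g\lambda}$, and $-1$ acts as $\theta$.

The set $\tilde K=\{e^\lambda\mid\lambda\in K\}$ is a central subgroup of $\hat L$, and $\hat L/\tilde K$ is extraspecial of order $2^{33}$. Let $T$ be its unique faithful irreducible module, of dimension $2^{16}$. By Proposition \ref{Prop:ext},
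\[
\tilde V=V_L^+\oplus V_L^{T,+}
\]
is a strongly rational VOA. Let $\zeta$ be its automorphism acting as $1$ and $-1$ on the two summands.

Let $P$ be the group of automorphisms of $\hat L$ that preserve $\tilde K$ and induce isometries of $L$. It acts on $V_L$.

\begin{lem}\label{Lem:P}
\begin{enumerate}[{\rm (1)}]
\item There is an exact sequence
\[
1\to\Hom(L/K,\{\pm1\})\to P\to O(L)\to1,
\]
and $E$ is a normal subgroup of $P$.
\item The group $\bar E$ acts on the VOA $\tilde V$, with $g$ acting on $V_L^{T,+}\subset S\otimes T$ as $g\otimes1$.
\item Every $\varphi\in P$ induces an automorphism of $V_L^+$ that extends to an automorphism $\tilde\varphi$ of $\tilde V$ normalizing $\bar E$ and commuting with $\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) An isometry $h$ preserves $K$ and $q$. So $\beta(hx,hy)+\beta(x,y)$ is alternating, and it is the polarization of a quadratic form $\eta$ on $L/K$. Then $e^\lambda\mapsto(-1)^{\eta(\lambda)}e^{h\lambda}$ is a lift of $h$ to $P$. The kernel is clear. The subgroup $E$ consists of the elements of $P$ that lie over $E\subset O(L)$ and act trivially on $\hat L/\tilde K$. Hence it is normal.

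(2), (3) By (1), $\varphi\in P$ commutes with $\theta$. Let $h$ be its image in $O(L)$. By the uniqueness of $T$, there is $j_\varphi\in GL(T)$ with $j_\varphi aj_\varphi^{-1}=\varphi(a)$ on $T$ for all $a\in\hat L$. The map $h\otimes j_\varphi$ shows that $V_L^{T,+}\circ\varphi\cong V_L^{T,+}$. So Theorem \ref{Thm:lift} gives an extension $\tilde\varphi$ commuting with $\zeta$. By Schur's lemma, it acts on $V_L^{T,+}$ as a multiple of $h\otimes j_\varphi$.

For $g\in E$ we may take $j_g=1$, so $\tilde g$ is a scalar on $T$. The invariant form of $\tilde V$ is non-degenerate on $T$, so this scalar is $\pm1$. Thus exactly one of the two extensions of $g$ is trivial on $T$, and it acts as $g\otimes1$. This proves (2). Conjugation by $\tilde\varphi$ preserves the property of being trivial on $T$, which proves (3).
\end{proof}

We now define
\[
W=\tilde V^{\bar E}=V_L^E\oplus B,\qquad B=(S\otimes T)^E.
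\]
It is strongly rational by Theorem \ref{Thm:orb} (1), and $\zeta$ and all the $\tilde\varphi$ act on it. By Proposition \ref{Prop:uni}, first $V_L^E$ and then $W$ are unitary.

The space $L_1/K$ is a hyperplane of $L/K$, so its bilinear form has a one-dimensional radical. Hence $\hat L_1/\tilde K$ has exactly two irreducible modules $T_+$ and $T_-$ on which $-1$ acts as $-1$. They have dimension $2^{15}$, we have $T=T_+\oplus T_-$, and $e^\gamma$ interchanges the two summands.

Let $\iota\in\Hom(L/K,\{\pm1\})$ have kernel $L_1/K$. We may take $j_\iota=\pm1$ on $T_\pm$. So $D=\la\zeta,\tilde\iota\ra\subset\Aut W$ is abelian of order $4$, and its eigenspaces are
\begin{equation}\label{Eq:four}
W^0=V_{L_1}^E,\qquad A=(V_{L_1+\gamma})^E,\qquad B_\pm=(S\otimes T_\pm)^E.
\end{equation}

\subsection{A second description of $W^0$}
Two twisted group algebras of $L_1$ with the same commutator map are isomorphic as graded algebras. So we may regard our $\C\{L_1\}$ as a subalgebra of $\C\{L_0\}$, and $V_{L_1}$ as a subVOA of $V_{L_0}$.

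The subalgebra $\C\{R\}$ is commutative and $\C^\times$ is divisible. Hence, by \eqref{Eq:eps}, we can extend the family $(e^\lambda)_{\lambda\in L_2}$ to a homogeneous basis $(e^\lambda)_{\lambda\in R}$ of $\C\{R\}$ with $e^\lambda e^\nu=e^{\lambda+\nu}$. Since $L_0=R+L_1$ and $R\cap L_1=L_2$, the rule
\[
g(e^\lambda e^\nu)=e^{g\lambda}e^{g\nu}\qquad(\lambda\in R,\ \nu\in L_1)
\]
is well defined. It is multiplicative because $g$ preserves the commutator map. Thus $E$ acts on $V_{L_0}$, extending its action on $V_{L_1}$.

For $i\in I$, the zero modes of $e^{\alpha_i}$, $\alpha_i(-1)\mathbf 1$ and $e^{-\alpha_i}$ form a standard $\mathfrak{sl}_2$-triple $(\mathsf e_i,\mathsf h_i,\mathsf f_i)$. These triples commute with each other and integrate to an action of $SL_2(\C)^I$ on $V_{L_0}$ by automorphisms. Consider the matrices
\[
X=\sqrt{-1}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Z=\sqrt{-1}\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
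H=\frac{X+Z}{\sqrt2}.
\]
For $b\subset I$, let $X_b$ have component $X$ at each $i\in b$ and $1$ elsewhere, and define $Z_b$ and $H_b$ in the same way. Set $\sigma=H_I$. We have $H^2=-1$, and conjugation by $H$ interchanges $X$ and $Z$. Since $\la\lambda|\alpha_I\ra$ is even for $\lambda\in L_0$, we obtain
\begin{equation}\label{Eq:sigma}
\sigma^2=1,\qquad \sigma Z_b\sigma=X_b.
\end{equation}

\begin{lem}\label{Lem:sigma}
For $b\in\RM(1)$, we have $s_b=X_b$ on $V_{L_0}$. The automorphism $\sigma$ commutes with the translations and preserves $W^0$.
\end{lem}
\begin{proof}
The VOA $V_{L_0}$ is generated by the vectors $e^{\pm\alpha_i}$ and the vectors $e^\nu$, where $\nu=\frac12\alpha_F$ for a $4$-flat $F$. Both $s_b$ and $X_b$ interchange $e^{\alpha_i}$ and $e^{-\alpha_i}$ for $i\in b$, and fix them for $i\notin b$.

For the $i$-th triple, $e^\nu$ is invariant if $i\notin F$. It is a highest weight vector of weight $1$ if $i\in F$. Hence
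\[
X_be^\nu=\prod_{i\in F\cap b}(\sqrt{-1}\,\mathsf f_i)\,e^\nu=\sqrt{-1}^{\,|F\cap b|}\,e^{-\alpha_{F\cap b}}e^\nu .
\]
Here $|F\cap b|\in\{0,8,16\}$ and $\alpha_{F\cap b}\in L_2$. By \eqref{Eq:eps}, the right-hand side is $e^{\nu-\alpha_{F\cap b}}=s_be^\nu$. Thus $s_b=X_b$.

The translations permute the triples, so they commute with $\sigma$. On the component of $V_{L_0}$ of lattice degree $\lambda$, the map $Z_b$ acts as $\sqrt{-1}^{\,\la\lambda|\alpha_b\ra}$. By Lemma \ref{Lem:lat} (1), $W^0$ is therefore the common fixed space of the translations and of all $X_b$ and $Z_b$ with $b\in\RM(1)$. By \eqref{Eq:sigma}, $\sigma$ preserves it.
\end{proof}

\subsection{An extra automorphism of $W$}
The following proposition is the main step.

\begin{prop}\label{Prop:key}
The $W^0$-module $A\circ\sigma$ is isomorphic to $B_+$ or $B_-$.
\end{prop}
\begin{proof}
Throughout, $a$ and $b$ range over $\RM(1)$ and $t$ over the translations. With the usual lattice vertex operators,
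\[
M=V_{L_0+\gamma}=M(1)\otimes\bigl(\C\{L_0\}\otimes_{\C\{L_1\}}\C\{L_1+\gamma\}\bigr)
\]
is a $V_{L_0}$-module twisted by $\exp(2\pi\sqrt{-1}\gamma(0))=Z_I$. The group $E$ acts on all three factors. We let $Z_b$ act in lattice degree $\lambda$ as $\sqrt{-1}^{\,\la\lambda|\alpha_b\ra}$. Each of these operators $g$ implements the automorphism of the same name, that is, $gY_M(v,z)g^{-1}=Y_M(gv,z)$.

Since $\la\gamma|\alpha_b\ra\in4\Z$, the common fixed space of the $Z_b$ in $M$ is $V_{L_1+\gamma}$. The commutator of $s_a$ and $Z_b$ acts in degree $\lambda$ as $(-1)^{\la\lambda|\alpha_{a\cap b}\ra}$. This sign is $1$ on $L_0+\gamma$, because $a\cap b\in\RM(2)\subset\RM(2)^\perp$ and $16$ divides $|a\cap b|$. Let $N$ be the common fixed space of the $s_b$ in $M$. Then the operators $Z_b$ and $t$ preserve $N$, and their common fixed space in $N$ is $A$.

Next we find the lowest weight space of $N$. All coordinates of a vector in $L_0+\gamma$ lie in $\frac14+\frac12\Z$. So the minimal norm is $8$, and it is attained exactly at the vectors $\gamma_c=\gamma-\frac12\alpha_c$ with $c\in\RM(2)$. By \eqref{Eq:div} and Lemma \ref{Lem:lat} (1), these lie in $L_1+\gamma$. We have $s_be^{\gamma_c}=e^{\gamma_{c+b}}$ and $te^{\gamma_c}=e^{\gamma_{tc}}$, and $tc+c\in\RM(1)$ because $c$ is quadratic. Hence the sums of the $e^{\gamma_c}$ over the cosets of $\RM(1)$ in $\RM(2)$ form a basis of the weight $4$ space $N_4$. It follows that $\dim N_4=2^{15}$, and that every $Z_b$ and every $t$ fixes $N_4$ pointwise.

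Now we pass to $M\circ\sigma$. By \eqref{Eq:sigma} and Lemma \ref{Lem:sigma}, it is twisted by $X_I=s_I$, which restricts to $\theta$ on $V_{L_1}$. On $M\circ\sigma$, the operators $s_b$, $Z_b$ and $t$ implement the automorphisms $Z_b$, $s_b$ and $t$, respectively. In particular, $N$ is a $\theta$-twisted $V_{L_1}$-submodule of $M\circ\sigma$. By Section \ref{Sec:lat}, $N\cong S\otimes N_4$, and $N_4$ is an $\hat L_1$-module.

Each generator $g\in\{s_b,t\}$ of $E$ is implemented on $N$ by an operator that is trivial on $N_4$. Since the Heisenberg algebra generates $N$ from $N_4$, this operator is $g\otimes1$. Therefore
\[
A\circ\sigma\cong(S\otimes N_4)^E.
\]
It also follows that $e^{g\lambda}$ and $e^\lambda$ act in the same way on $N_4$, for all $g\in E$ and $\lambda\in L_1$. By \eqref{Eq:eps} and Lemma \ref{Lem:lat} (2), $\tilde K$ acts trivially on $N_4$. As $\dim N_4=2^{15}$, we conclude that $N_4\cong T_+$ or $N_4\cong T_-$.
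\end{proof}

We choose the labels so that $A\circ\sigma\cong B_+$.

\begin{prop}\label{Prop:extra}
We have $D\cong\Z_2^2$. The restriction of $\sigma$ to $W^0$ extends to an automorphism $\tilde\sigma$ of $W$, and the three involutions of $D$ are conjugate in $\Aut W$.
\end{prop}
\begin{proof}
By Theorem \ref{Thm:orb} (2), the modules \eqref{Eq:four} form the character group of $D$ under fusion. Since $A$ has order $2$, so does $B_+\cong A\circ\sigma$. Hence $D\cong\Z_2^2$ and $B_-\cong A\boxtimes B_+$. As $\sigma^2=1$, conjugation by $\sigma$ interchanges the classes of $A$ and $B_+$, and so it fixes the class of $B_-$. Theorem \ref{Thm:lift} now gives $\tilde\sigma$, which interchanges $A$ and $B_+$.

Let $\chi=(-1)^{\la\gamma|\cdot\ra}\in\Hom(L/K,\{\pm1\})$. We may take $j_\chi=e^\gamma$, so $\tilde\chi$ preserves $W^0$ and $A$ and interchanges $B_+$ and $B_-$. Thus $\la\tilde\sigma,\tilde\chi\ra$ permutes $A$, $B_+$ and $B_-$ transitively, and the last claim follows.
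\end{proof}

\subsection{Finiteness of $\Aut W$}

\begin{thm}\label{Thm:finite}
$W$ has only finitely many automorphisms.
\end{thm}
\begin{proof}
The VOA $V_L^E=(V_L^+)^{\bar E}$ has finitely many irreducible modules. So a subgroup of finite index in $\Aut V_L^E$ fixes all of their classes. By Theorem \ref{Thm:lift}, its elements extend to $V_L^+$, whose automorphism group is finite. Hence $\Aut V_L^E$ is finite.

The fixed points of $\zeta$ in $W$ are $V_L^E$. So the centralizer of $\zeta$ in $\Aut W$ maps to $\Aut V_L^E$ with kernel $\la\zeta\ra$, and it is finite. By Proposition \ref{Prop:extra}, the same holds for each involution of $D$. Now apply Proposition \ref{Prop:Tits}.
\end{proof}

\section{Primary vectors of low weight}
In this section, we prove the two theorems of the introduction.

\subsection{The fixed points of $\Aut W$}
Let $\Vir_i\subset M(1)$ be the Virasoro VOA of central charge $1$ generated by $\frac14\alpha_i(-1)^2\mathbf 1$. It is the space of $\mathfrak{sl}_2$-invariants in $V_{\Z\alpha_i}$ (see \cite{DG98}).

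\begin{lem}\label{Lem:Vir}
Let $v\in M(1)^{O(\h)}\cap\bigotimes_{i\in I}\Vir_i$ be homogeneous of weight at most $7$. Then $v\in\Vir$.
\end{lem}
\begin{proof}
We view $M(1)$ as the polynomial ring in the $\alpha_i(-m)$ with $m\ge1$. The \emph{symbol} of a non-zero vector is its component of highest polynomial degree. The symbol of a normally ordered product is the product of the symbols, and $\partial=L(-1)$ is a derivation preserving the degree.

Let $Q$ be the space of quadratic forms in variables $x(-m)$, $m\geq1$, and let $Q_0$ be the span of the $\partial^j(x(-1)^2)$, $j\ge0$. For $f\in Q$, let $f_i$ be the result of substituting $\alpha_i$ for $x$, and put $p(f)=\sum_if_i$. Extend $p$ to a ring homomorphism on $\Sym Q$. By the first fundamental theorem for $O(\h)$, its image is $M(1)^{O(\h)}$.

The polynomials $\partial^j(\alpha_i(-1)^2)$ are algebraically independent, because for each $i$ the $j$-th one is the first to involve $\alpha_i(-j-1)$. So the ordered Virasoro monomials spanning $\bigotimes\Vir_i$ have linearly independent symbols. Hence the symbol of any vector of $\bigotimes\Vir_i$ is a polynomial in the $f_i$ with $f\in Q_0$.

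We may assume that $v\ne0$. Write its symbol as $p(\Phi)$ with $\Phi\in\Sym^kQ$ and $k\le3$. Choose $k$ distinct indices in $I$, and take the part of $p(\Phi)$ that is quadratic in the variables of each chosen index. As an element of $Q^{\otimes k}$, this part is $k!$ times the symmetric tensor $\Phi$. By the previous paragraph it lies in $Q_0^{\otimes k}$. So $\Phi\in\Sym^kQ_0$, and $p(\Phi)$ is the symbol of a vector of $\Vir$ of the same weight as $v$. We subtract that vector from $v$ and conclude by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:1}]
By Theorem \ref{Thm:finite}, $\Aut W$ is finite. Hence $U$ is strongly rational by Theorem \ref{Thm:orb} (1) and unitary by Proposition \ref{Prop:uni} (1).

Let $v\in U_n$ with $n\le7$. Since $\zeta$ fixes $v$, we have $v\in V_L^E$. By Lemma \ref{Lem:P}, $v$ is fixed by $P$. Invariance under $\Hom(L/K,\{\pm1\})$ gives $v\in V_K$. As $K$ has minimal norm $16$, we obtain $v\in M(1)^{O(L)}$. The $O(\h)$-module $M(1)_n$ is a sum of direct summands of modules $\h^{\otimes r}$ with $r\le7$. So Lemma \ref{Lem:tensor} gives $v\in M(1)^{O(\h)}$.

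In particular, $v\in W^0$, and so $\sigma v=\tilde\sigma v=v$. Every $\mathsf h_i$ annihilates $v$, and hence so does $\sigma\mathsf h_i\sigma=\mathsf e_i+\mathsf f_i$. These two elements generate the $i$-th copy of $\mathfrak{sl}_2$. Since $v\in V_R$, it follows that $v\in\bigotimes_i\Vir_i$. By Lemma \ref{Lem:Vir}, $v\in\Vir$.
\end{proof}

\subsection{The diagonal theory of $W$}
The \emph{diagonal theory} of $W$ has state space $\mathcal H=\bigoplus_MM\otimes M'$, where $M$ runs over the irreducible $W$-modules and $M'$ is the contragredient module. It is a modular invariant conformal full field algebra \cite{HK07,HK10}. By Proposition \ref{Prop:uni} (2), every $M$ is unitary.

\begin{proof}[Proof of Theorem \ref{Thm:2}]
Since $L$ has minimal norm $8$ and $B$ has lowest weight $4$, we have $W_n=M(1)^E_n$ for $n\le3$. The group $E$ contains $-1$ and is irreducible on $\h$. So $W_1=0$, and the spaces $W_2\cong(\Sym^2\h)^E$ and $W_3\cong(\h\otimes\h)^E$ are one-dimensional. Hence $W_n\subset\Vir$ for $n\le3$. The subspace $T\subset W_4$ consists of primary vectors, so $W$ has minimal weight $4$.

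Let $g\in E$ have eigenvalues $\exp(2\pi\sqrt{-1}r_j)$ on $\h$, with $0\le r_j<1$. Every irreducible $g$-twisted $V_L$-module has lowest weight at least $\frac14\sum_jr_j(1-r_j)$ (see \cite{BK04}). This bound is $2$ for a non-central involution, $3$ for an element of order $4$, and $4$ for $-1$. The irreducible untwisted modules other than $V_L$ have lowest weight at least $2$, because $L^*$ has minimal norm $4$. By Theorem \ref{Thm:orb} (3), an irreducible $V_L^E$-module of lowest weight less than $2$ therefore occurs in $V_L$. Such a module is either $V_L^E$ itself or a submodule of $V_L^-$ of lowest weight $1$.

Let $M$ be an irreducible $W$-module of lowest weight less than $2$, and let $N\subset M$ be an irreducible $V_L^E$-submodule with the same lowest weight. If $N\cong V_L^E$, then $M$ has a non-zero vector annihilated by $L(-1)$, and $M\cong W$.

Suppose instead that $N$ embeds in $V_L^-$. Then $M$ has integral weights. Since $B$ is a simple current, $B\boxtimes N$ is irreducible. A non-zero intertwining operator among irreducible modules does not vanish on any pair of non-zero vectors \cite[Proposition 11.9]{DL93}. Applied to the action of $W$ on $M$, this shows that $B\boxtimes N$ embeds in $M$. Applied to the twisted action of $V_L^-$ on $V_L^{T,+}$, it shows that $B\boxtimes N$ embeds in $V_L^{T,-}$. The weights of $V_L^{T,-}$ lie in $\frac12+\Z$, which is a contradiction.

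Thus every summand of $\mathcal H$ with $M\not\cong W$ has $h+\bar h\ge4$. In $W\otimes W$, the smallest positive value of $h+\bar h$ on a primary vector is $4$. Hence the gap is $4$.
\end{proof}

\begin{rmk}
By Theorem \ref{Thm:1}, the diagonal theory of $U$ has no holomorphic primary of weight $1,\dots,7$. However, its gap is at most $2$: the weight one space of $V_L$ lies in $\zeta$-twisted $W$-modules, so $U$ has an irreducible module of lowest weight $1$. The two theorems therefore cannot simply be combined to give a gap greater than $4$.
\end{rmk}

\end{document}
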